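# On the critical dimension of analytic observation sets for the heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the heat equation on a bounded $C^1$ domain of $\mathbb R^n$, or on a compact analytic manifold, observed on a fixed real-analytic submanifold of dimension $k$. We prove that if $k\ge n/2$, almost every such submanifold is an observation set in every positive time. The bound is sharp. If $k\le n/2-1$, no submanifold has this property, whatever the domain, and on the round sphere none has it for $k<n/2$. We also prove that almost every Euclidean sphere bounding a ball in the domain is an observation set. The proofs combine holomorphic families of poorly observed functions with an auxiliary polynomial argument.

## 1. Introduction

### 1.1. Observability from submanifolds

Let $n\ge2$. Throughout, $\Omega$ satisfies one of two hypotheses.

- **(H1)** $\Omega\subset\mathbb R^n$ is a bounded, connected, locally star-shaped Lipschitz domain, with Dirichlet conditions. This covers $C^1$ domains and convex domains [AEWZ].
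- **(H2)** $\Omega$ is a compact connected real-analytic Riemannian manifold of dimension $n$ without boundary.

Let $A=-\Delta$, and let $u(t)=e^{-tA}u_0$ be the solution of the heat equation with datum $u_0\in L^2(\Omega)$. As in Green, Le Balc'h, Martin and Orsoni [GLMO], the equation is *observable from $\omega$ at time $T$* if
$$\|u(T)\|_{L^\infty(\Omega)}\le C\int_0^T\sup_{x\in\omega}|u(t,x)|\,dt\qquad\text{for all }u_0 .$$

It is proved in [GLMO] that every set of Hausdorff dimension greater than $n-1$ has this property. Nodal sets show that dimension alone cannot give more. Yet on an interval almost every single point is an observation set, by Dolecki's theorem [Dol]. We determine what replaces Dolecki's theorem in higher dimension, without any product structure on $\Omega$.

Our estimates take the following stronger form.

**Definition 1.1.** Let $X$ be a cube or a sphere, $f:X\to\Omega$ a real-analytic map, and $\frac12<\beta<1$. We say that $f$ satisfies $(O_\beta)$ if, for every measurable $Z\subset X$ of positive measure, there is $C>0$ such that
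$$\|u(T)\|_{L^\infty(\Omega)}\le C\exp\big(CT^{-\beta/(1-\beta)}\big)\int_0^T\!\!\int_Z|u(t,f(z))|\,dz\,dt$$
for all $T>0$ and $u_0\in L^2(\Omega)$.

### 1.2. Main results

Let $X=[-1,1]^k$, let $f_0:X\to\Omega$ be real-analytic, and let $0<\varepsilon<1$. Put
$$f_\xi(z)=f_0(z)+\sum_{\alpha\in\mathbb N^k}\varepsilon^{|\alpha|+1}\,\xi_\alpha z^\alpha ,$$
where the $\xi_\alpha$ are independent and uniformly distributed in $[-1,1]^n$. Under (H2) this formula is read in an analytic chart.

**Theorem 1.2.** *Let $n/2\le k\le n-1$. For almost every $\xi$ such that $f_\xi(X)\subset\Omega$, the map $f_\xi$ satisfies $(O_\beta)$ for every $\beta\in\big(\frac{n+1}{2k+2},1\big)$. In particular, the heat equation is observable from $f_\xi(X)$ at every time $T>0$.*

Since $f_0$ and $\varepsilon$ are arbitrary, an arbitrarily small analytic deformation turns any analytic piece of dimension at least $n/2$ into an observation set. The next result shows that $n/2$ cannot be lowered.

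**Theorem 1.3.** *Let $k\ge0$, and let $\omega$ be contained in finitely many images of $[-1,1]^k$ under real-analytic maps into $\Omega$.*

1. *If $k<n/2-1$, the heat equation is not observable from $\omega$ at any time.*
2. *If $k=n/2-1$, or if $\Omega$ is the round sphere $\mathbb S^n$ and $k=(n-1)/2$, it is not observable from $\omega$ at small times.*

Thus $k\ge n/2$ is the exact condition under which small-time observation is possible on every $\Omega$. For even $n$ it is the exact condition on each individual $\Omega$. For odd $n$, we do not settle the single value $k=(n-1)/2$ in Euclidean domains.

Our third result needs only finitely many parameters.

**Theorem 1.4.** *Assume (H1), and consider balls with $\overline{B(a,s)}\subset\Omega$. The map $\theta\mapsto a+s\theta$ on $\mathbb S^{n-1}$ satisfies $(O_\beta)$ for all $\beta\in(\frac34,1)$ in the following cases:*

1. *$n\ge3$, for every radius $s$ and almost every centre $a$;*
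2. *$n=2$, for every centre $a$ and almost every radius $s$.*

The following comments place these results in the literature.

- **Large sets.** Observability from open sets on smooth domains was proved in [LR], and from sets of positive measure under (H1) in [AEWZ]. Sets of dimension close to $n$ were treated in [BM], and all dimensions above $n-1$ in [GLMO]. Logarithmic refinements at dimension $n-1$ appear in [HWW, Xie]. These criteria do not cover smooth hypersurfaces.
- **Hypersurfaces.** Galkowski and Léautaud [GL] observe both $u$ and its normal derivative. Castro and Zuazua [CZ] let the submanifold move in time. Here the submanifold is fixed and only $u$ is observed. Lower bounds for restrictions of individual eigenfunctions are studied in [BR, TZ].
- **Small sets.** The examples in [Sam, GLMO] use separation of variables in product domains. Finite sets are never observation sets in a domain of dimension $n\ge2$ [Cor, GLMO]. Theorem 1.3 extends this obstruction, for small times, to all $k\le n/2-1$.
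- **Algebraic curves.** It is asked in [GLMO] whether some algebraic curve, other than a line parallel to an axis, observes the heat equation on the square. By Theorem 1.4 almost every circle does, in every planar domain satisfying (H1).
- **Method.** We borrow from transcendence theory the scheme of constructing an auxiliary polynomial by linear algebra and then extrapolating. For related Bernstein inequalities on transcendental submanifolds, see [CP, Bru].

By duality we obtain null-controllability with a bounded scalar density.

**Corollary 1.5.** *Let $f$ satisfy $(O_\beta)$, and let $Z$ have positive measure. For $T>0$ and $y_0\in L^2(\Omega)$ there is $h\in L^\infty((0,T)\times Z)$, of norm at most $C\exp(CT^{-\beta/(1-\beta)})\|y_0\|_{L^2}$, such that the solution of*
$$\partial_ty+Ay=\int_Z h(t,z)\,\delta_{f(z)}\,dz,\qquad y(0)=y_0,$$
*satisfies $y(T)=0$.*

Here $y$ is defined by its eigenfunction coefficients. To prove the corollary, let $u_0$ run over finite sums of eigenfunctions. By $(O_\beta)$, the form $u(T-\cdot,f(\cdot))\mapsto-\int_\Omega y_0\,u(T)$ is bounded for the norm of $L^1((0,T)\times Z)$. The Hahn–Banach theorem provides $h$.

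## 2. Proof of the main observability estimate

### 2.1. The low-frequency estimate

Let $\Lambda$ be large and $\ell=\log\Lambda$. Let $E_\Lambda$ be the complex span of the eigenfunctions with eigenvalue at most $\Lambda$, with the $L^2$ norm $\|\cdot\|$. Put $N=\dim E_\Lambda$ and $\mathsf A=A/\Lambda$. Constants $c,C$ do not depend on $\Lambda$.

For a polynomial $q$, let $|q|_1$ be the sum of the moduli of its coefficients. Then $\|q(\mathsf A)\|\le|q|_1$ on $E_\Lambda$. We use the maximum norm $|z|$ for complex vectors, and write $|\alpha|$ for the length of a multi-index.

We use four standard facts.

**(W)** One has $N=c_\Omega\Lambda^{n/2}+O(\Lambda^{(n-1)/2}\ell)$. See [NS] for Courant's estimate on Lipschitz domains, and [Hör] for (H2).

**(E)** Each compact subset of $\Omega$ has a complex neighbourhood to which all $u\in E_\Lambda$ extend holomorphically, with $|u|\le Ce^{C\sqrt\Lambda}\|u\|$. This follows from interior analyticity of the harmonic function $\cosh(\tau\sqrt A)u$.

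**(J)** Each point of $\Omega$ is the centre of a complex ball $\mathbb B$ with the following property. If $D=\lceil C_0\sqrt\Lambda\rceil$ and $C_0$ is large, then
$$e^{-CD}\|u\|\le\max_{|\gamma|\le D}|\partial^\gamma u(x)|\le e^{CD\ell}\|u\|,\qquad x\in\mathbb B,\ u\in E_\Lambda .$$
The upper bound follows from (E). For the lower bound, use the spectral inequality $\|u\|\le Ce^{C\sqrt\Lambda}\|u\|_{L^2(B)}$ on a small real ball $B$ ([AEWZ, Theorem 3], [JL]). On $B$, the Taylor polynomial of degree $D$ at $x$ approximates $u$ within $C2^{-D}e^{C\sqrt\Lambda}\|u\|$, and this error can be absorbed.

**(P)** Let $\mathcal X\subset\mathbb C^k$ be open and connected, $X'\subset\mathcal X$ compact, and $Z\subset\mathcal X\cap\mathbb R^k$ of positive measure. There are $C$ and $\vartheta\in(0,1)$ such that all holomorphic $g$ on $\mathcal X$ satisfy
$$\sup_{X'}|g|\le C\|g\|_{L^1(Z)}^\vartheta\big(\sup_{\mathcal X}|g|\big)^{1-\vartheta}.$$
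This follows from [AEWZ, Theorem 4] and the two-constants theorem. Using charts, it also holds on a sphere.

The main estimate of this section involves time derivatives as well as values on the submanifold.

**Theorem 2.1.** *In the setting of Theorem 1.2, fix $\beta\in(\frac{n+1}{2k+2},1)$. For almost every $\xi$ with $f_\xi(0)\in\Omega$, there is a small polydisc $X'\subset\mathbb C^k$ about $0$ such that $f=f_\xi$ satisfies*
$$\|u\|\le e^{m}\max_{0\le j\le m}\ \sup_{z\in X'}|\mathsf A^ju(f(z))|,\qquad u\in E_\Lambda,\quad m=\Lambda^\beta,\tag{2.1}$$
*for all sufficiently large $\Lambda\in2^{\mathbb N}$.*

Here is the idea. If (2.1) often fails, the offending function can be chosen holomorphic in the parameters. Its parameter and time derivatives outnumber $N$, so they satisfy linear relations. Along the submanifold, these relations propagate smallness to derivatives of every order, which leads to a contradiction with (J).

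### 2.2. Proof of the low-frequency estimate

All polydiscs have equal radii, and those in a parameter space have real centres. A *shrinking* of a polydisc of radius $\delta$ is a polydisc contained in it, of radius at least $\Lambda^{-C}\delta$. Its *real cube* is the set of real points within $\delta/4$ of the centre.

The following lemma is proved in Appendix A.

**Lemma 2.2.** *Let $V$ be a Hilbert space and $\mathcal P\subset\mathbb C^d$ a polydisc, with $1\le d,\dim V,m\le\Lambda^C$. Consider a family of linear forms $\psi(w)$ on $V$, holomorphic in $w\in\mathcal P$ and of norm at most $e^m$. Put $|v|_w=\sup_\psi|\psi(w)v|$.*

*Suppose that the points $w$ admitting a unit vector $v$ with $|v|_w\le e^{-m}$ fill a proportion at least $1/\Lambda$ of the real cube. Then on a shrinking of $\mathcal P$ there is a holomorphic $V$-valued function $U$ with*
$$\Lambda^{-C}\le\|U(w)\|\le1,\qquad |U(w)|_w\le e^{-m}.$$

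It also produces holomorphic linear relations.

**Lemma 2.3.** *With $V,\mathcal P,m$ as above, let $F_{\alpha,j}:\mathcal P\to V$ be holomorphic, with norms at most $e^{m/2}$. Here $\alpha$ is a multi-index of fixed dimension with $|\alpha|\le\Lambda^C$, and the number of pairs $(\alpha,j)$ lies in $(\dim V,\Lambda^C]$. Then on a shrinking of $\mathcal P$ there are holomorphic functions $c_{\alpha,j}$ with*
$$\sum|c_{\alpha,j}|\le1,\qquad\Big\|\sum c_{\alpha,j}F_{\alpha,j}\Big\|\le e^{-m}.$$
*Moreover, for some $j$, one has $|\sum_\alpha c_{\alpha,j}(w)\zeta^\alpha|\ge\Lambda^{-C}$ for all these $w$ and all $\zeta$ in a shrinking of the unit polydisc.*

*Proof.* Apply Lemma 2.2 to the space of coefficient vectors, with the forms $c\mapsto\langle\sum c_{\alpha,j}F_{\alpha,j}(w),v\rangle$, $\|v\|=1$. At every $w$ these forms have a nontrivial common kernel. Divide the resulting vector by the square root of the number of coefficients.

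At the centre $w$, Parseval's identity gives an index $j$ and a point $\zeta$ of the unit torus where the last sum has modulus at least $\Lambda^{-C}$. The sum is $\Lambda^C$-Lipschitz in $\zeta$ on the closed unit polydisc. Its variation in $w$ is controlled by the Schwarz lemma. Hence the lower bound persists on shrinkings. ∎

We now reduce to finitely many parameters. By a countable covering, we may restrict $\xi_0$ to a small cube and rescale it. We also dilate $z$, so that $X'=\{|z|\le1\}$. For given $\Lambda$, freeze all $\xi_\alpha$ for which some $\alpha_i>\Lambda^\beta$. The family becomes
$$f_w(z)=f_1(z)+\sum_{\max\alpha_i\le\Lambda^\beta}\varepsilon_\alpha w_\alpha z^\alpha,\qquad\varepsilon_\alpha\ge c^{|\alpha|+1},$$
with $w$ uniform in $[-1,1]^d$ and $d\le\Lambda^C$. We can arrange that $f_w(z)\in\mathbb B$ for complex $|w|<4$ and $|z|\le2$. No constant below depends on the frozen coefficients.

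Call $v\in E_\Lambda$ *$(m,R)$-small at $w$* if $|\mathsf A^jv(f_w(z))|\le e^{-m}$ for $|z|\le1$ and $0\le j\le R$.

**Proposition 2.4.** *Let $V\subset E_\Lambda$ be a sum of eigenspaces. Let $\Lambda^\beta/3\le m\le\Lambda^\beta$ and $M=\lfloor m/\ell^4\rfloor$. Let $r\ge0$ be an integer with*
$$(r+1)M^k>\dim V,\qquad (r+1)D\le M,$$
*and put $R=rD\ell^2$. Let $U$ be a holomorphic $V$-valued function on a parameter polydisc of radius at least $e^{-C\ell^2}$. Assume that $\|U(w)\|\le1$ and that $U(w)$ is $(m,R)$-small at $w$ for every $w$.*

*Then there is a subpolydisc, of radius at least $e^{-C'\ell^2}$, such that for each $w$ in it*
$$\|P_w(\mathsf A)U(w)\|\le e^{-m/2}$$
*for some polynomial $P_w(\lambda)=\prod_\rho\frac{\lambda-\rho}{\max(1,|\rho|)}$ of degree at most $R$.*

*Proof.* **Step 1: Auxiliary polynomials.** A *stage* is a pair $s=(i,a)$, where $1\le i\le n$ and $a\le D$ is a power of two. There are $S\le C\ell$ stages, and we treat them successively.

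We keep a current parameter polydisc and a current polydisc $\{|z-z^s|\le\delta_s\}$, initially $\{|z|\le1\}$. Each stage replaces both by shrinkings. All radii therefore remain at least $e^{-C\ell^2}$.

At stage $s=(i,a)$, put $\zeta=(z-z^s)/\delta_s$ and $L=\lceil M/a\rceil\le2M/a$. Let $h$ be a monomial in $\zeta$ with all exponents at most $L$. Expanding $h$ in powers of $z$, we find a constant vector field $\partial_h$ in the variable $w$, of length at most $e^{CL\ell^2}$, such that
$$\partial_hf_w(z)=h(z)e_i .$$

For each $\alpha\in\{0,\dots,M-1\}^k$, choose a factorization $\zeta^\alpha=h_1\cdots h_a$ into such monomials. Put $Y_\alpha=\partial_{h_1}\cdots\partial_{h_a}$. On the polydisc of half the radius, Cauchy's estimates give $\|Y_\alpha U\|\le e^{CM\ell^2}\le e^{m/2}$.

The $(r+1)M^k$ functions $\mathsf A^jY_\alpha U$, $0\le j\le r$, take values in $V$. Lemma 2.3 gives coefficients with $\sum|c_{\alpha,j}|\le1$ and
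$$\Big\|\sum_{\alpha,j}c_{\alpha,j}(w)\,\mathsf A^jY_\alpha U(w)\Big\|\le e^{-m}.\tag{2.2}$$
It also gives new current polydiscs on which the polynomial in $\lambda$
$$Q_s(w,z)(\lambda)=\sum_{\alpha,j}c_{\alpha,j}(w)\,\zeta^\alpha\lambda^j$$
satisfies $\Lambda^{-C}\le|Q_s(w,z)|_1\le1$.

After the last stage, let $\mathcal P$ be the parameter polydisc and $\delta$ its radius. Fix $z_*$ in the last $z$-polydisc. Every monomial $h$ used above satisfies $|h(z_*)|\le1$. Define
$$Q_s(w)=Q_s(w,z_*),\qquad \mathbf Q(w)=\prod_sQ_s(w),\qquad G=rS .$$
Then $|\mathbf Q(w)|_1\le1$, $\deg\mathbf Q(w)\le G$, and $2DG\le R$.

**Step 2: Differentiation along the submanifold.** For a polynomial $q$, put
$$W_\gamma(w)[q]=\big(\partial_x^\gamma\, q(\mathsf A)U(w)\big)(f_w(z_*)).$$
For any holomorphic $E_\Lambda$-valued function $F$, the chain rule gives
$$(\partial_x^\gamma\partial_hF)(f_w(z_*))=\partial_h\big[(\partial_x^\gamma F)(f_w(z_*))\big]-h(z_*)\,(\partial_x^{\gamma+e_i}F)(f_w(z_*)).$$
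Iterating, we obtain for $\gamma_i\ge a$ and $q$ independent of $w$
$$\big(\partial_x^{\gamma-ae_i}q(\mathsf A)Y_\alpha U\big)(f_w(z_*))=\sum_{I\subset\{1,\dots,a\}}\ \prod_{l\notin I}\big(-h_l(z_*)\big)\ \partial_I\,W_{\gamma-|I|e_i}[q],\tag{2.3}$$
where $\partial_I=\prod_{l\in I}\partial_{h_l}$.

**Step 3: Induction on the order.** For $0\le p\le D$, let $\mathcal P_p$ be concentric with $\mathcal P$, of radius $\delta(1-\frac p{2D})$. Define
$$\eta_p=\sup\big|W_\gamma(w)[\mathbf Q(w)^{2p}q]\big|,$$
where the supremum is over $|\gamma|=p$, $w\in\mathcal P_p$, $|q|_1\le1$ and $\deg q\le2(D-p)G$. Smallness gives $\eta_0\le e^{-m}$. We claim that
$$\eta_p\le e^{CD\ell-m}+\sum_{\nu=1}^pK_p^\nu\,\eta_{p-\nu},\qquad K_p=\exp(C\ell^2M/p).\tag{2.4}$$

Fix admissible $\gamma$, $w_0$ and $q$, with $p\ge1$. Choose $i$ with $\gamma_i\ge p/n$, and let $a$ be the largest power of two not exceeding $\gamma_i$. For the stage $s=(i,a)$ we have $L\le4nM/p$.

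Write $\mathbf Q_0=\mathbf Q(w_0)$ and $q_j=\lambda^jq\prod_{s'\ne s}Q_{s'}(w_0)$. Apply (2.3) at $w_0$ to the polynomial $\mathbf Q_0^{2p-1}q_j$, multiply by $c_{\alpha,j}(w_0)$, and sum over $\alpha,j$. By (2.2) and (J), the left side has modulus at most $e^{CD\ell-m}$. The terms with $I=\emptyset$ add up to
$$(-1)^aW_\gamma(w_0)[\mathbf Q_0^{2p}q].$$

Consider a term with $|I|=\nu\ge1$. Expand
$$\mathbf Q_0^{2p-1}=\sum_l\binom{2p-1}{l}\mathbf Q(w)^{2p-1-l}\big(\mathbf Q_0-\mathbf Q(w)\big)^l .$$
The terms with $l>\nu$ vanish to order greater than $\nu$ at $w_0$. They do not contribute to $\partial_I$ there.

For $l\le\nu$ we have $2p-1-l\ge2(p-\nu)$. So the sum of the remaining terms, multiplied by $q_j$, equals $\mathbf Q(w)^{2(p-\nu)}\tilde q(w)$, where $\tilde q$ is holomorphic in $w$ and
$$|\tilde q(w)|_1\le(8D)^\nu,\qquad\deg\tilde q(w)\le\deg q+2\nu G\le2(D-p+\nu)G .$$
The function $W_{\gamma-\nu e_i}(w)[\mathbf Q(w)^{2(p-\nu)}\tilde q(w)]$ is therefore bounded by $(8D)^\nu\eta_{p-\nu}$ on $\mathcal P_{p-\nu}$.

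By Cauchy's estimates, applying $\partial_I$ at $w_0\in\mathcal P_p$ costs a factor at most $(2De^{CL\ell^2}/\delta)^\nu$. There are at most $D^\nu$ sets $I$ of size $\nu$, and $\sum|c_{\alpha,j}|\le1$. This proves (2.4).

Since $K_p\ge1$ is decreasing in $p$, induction in (2.4) gives
$$\eta_p\le e^{CD\ell-m}\prod_{p'=1}^p(3K_{p'})\le e^{-m+CM\ell^3}.$$
The last step uses $\sum_{p'\le D}1/p'\le C\ell$.

**Step 4: Conclusion.** Take $q=\mathbf Q(w)^{2(D-p)}$ in the definition of $\eta_p$. All derivatives of order at most $D$ of $\mathbf Q(w)^{2D}(\mathsf A)U(w)$ at $f_w(z_*)$ are then bounded by $e^{-m+CM\ell^3}$. By (J),
$$\|\mathbf Q(w)^{2D}(\mathsf A)U(w)\|\le e^{-m+CM\ell^3},\qquad w\in\mathcal P_D .$$

Write $\mathbf Q(w)^{2D}=\kappa P_w$, with $P_w$ normalized as in the statement. Then $|\kappa|$ is the Mahler measure of $\mathbf Q(w)^{2D}$. This measure is multiplicative, and that of $Q_s$ is at least $2^{-r}|Q_s|_1$. Hence
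$$|\kappa|\ge(2^{-r}\Lambda^{-C})^{2DS}\ge e^{-CM\ell^2}.$$
Since $M\ell^3=o(m)$, the proposition follows. ∎

*Proof of Theorem 2.1.* By Fubini's theorem and the Borel–Cantelli lemma, it suffices to show that, for large $\Lambda$, (2.1) fails on a proportion less than $1/\Lambda$ of $[-1,1]^d$. Suppose otherwise, and let $m=\Lambda^\beta$.

**Step 1: A polynomial filter.** Lemma 2.2 gives a holomorphic $U$ with $\Lambda^{-C}\le\|U\|\le1$ such that $U(w)$ is $(m,m)$-small at $w$.

Take $V=E_\Lambda$ and $r+1=\lfloor M/D\rfloor$. Since $\beta(k+1)-\frac12>\frac n2$, (W) gives $(r+1)M^k>N$. Proposition 2.4 provides polynomials $P_w$ of degree at most $R\le m/\ell^2$.

**Step 2: Localization in the spectrum.** At the centre of the resulting polydisc, $U$ has a component of norm at least $\Lambda^{-C}$ in some eigenspace, with eigenvalue $\lambda_0$. By the Schwarz lemma this persists on a shrinking. Let $V'\subset E_\Lambda$ be the sum of the eigenspaces with $|\lambda-\lambda_0|\le2$, and let $\Pi$ be the orthogonal projection onto $V'$.

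Factor $P_w=P'P''$, where $P'$ contains the roots within $1/\Lambda$ of $\lambda_0/\Lambda$. Each factor of $P''$ has modulus at least $1/(2\Lambda)$ at $\lambda_0/\Lambda$. Each factor of $P'$ obeys the same bound on the spectrum of $\mathsf A$ outside $V'$. Thus $v=P''(\mathsf A)U(w)$ satisfies
$$\|\Pi v\|\ge\Lambda^{-C}(2\Lambda)^{-R},\qquad\|v-\Pi v\|\le(2\Lambda)^Re^{-m/2},\qquad\sup_{|z|\le1}|v(f_w(z))|\le2^Re^{-m}.$$
Since $R\ell+D=o(m)$, (E) shows that $\Pi v/\|\Pi v\|$ is $(m/3,0)$-small at $w$. This holds for every $w$ in a polydisc of radius at least $e^{-C\ell^2}$.

**Step 3: A second application.** Lemma 2.2, applied to $V'$, gives a holomorphic $V'$-valued function $U'$ that is $(m/3,0)$-small, with $\Lambda^{-C}\le\|U'\|\le1$. By (W), $\dim V'\le C\Lambda^{(n-1)/2}\ell$. Since $k\ge n/2$,
$$\beta k>\frac{k(n+1)}{2k+2}>\frac{n-1}2 .$$
So Proposition 2.4 applies to $V'$ with $m/3$ in place of $m$ and with $r=0$. Now $P_w=1$, whence $\|U'(w)\|\le e^{-m/6}$. This is a contradiction. ∎

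### 2.3. The Lebeau–Robbiano argument

The next lemma, applied along a sequence of exponents decreasing to $\frac{n+1}{2k+2}$, completes the proof of Theorem 1.2. Its second step is the telescoping argument of [LR, Mil].

**Lemma 2.5.** *Let $f:X\to\Omega$ be analytic and $\frac12<\beta_0<\beta<1$. Suppose that (2.1) holds with $m=\Lambda^{\beta_0}$ for all large $\Lambda\in2^{\mathbb N}$, where $X'$ is either $X$ or the polydisc of Theorem 2.1. Then $f$ satisfies $(O_\beta)$.*

*Proof.* **Step 1: Observation on a short interval.** Let $v\in E_\Lambda$. By (2.1), (E) and (P),
$$\|v\|\le e^{Cm}\max_{j\le m}\|\mathsf A^jv\circ f\|_{L^1(Z)} .$$

Let $p=\lceil m\rceil$ and $g(t)=(e^{-t\mathsf A}v)(f(z))$. On $[0,1]$, the Taylor polynomial of $g$ of degree $2p-1$ approximates $g$ within $e^{Cm}\|v\|/(2p)!$. Its coefficients are bounded by $C^p$ times its $L^1(0,1)$ norm. Therefore, for $j\le m$,
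$$|\mathsf A^jv(f(z))|\le p!\,C^p\Big(\int_0^1|g|\,dt+\frac{e^{Cm}\|v\|}{(2p)!}\Big).$$
Since $p!/(2p)!\le p^{-p}$, the last term can be absorbed. Rescaling time and rounding $\Lambda$ up to a large power of two, we get
$$\|v\|\le Ce^{\Lambda^\beta}\int_0^{1/\Lambda}\!\!\int_Z|e^{-tA}v(f(z))|\,dz\,dt,\qquad v\in E_\Lambda,\ \Lambda\ge1 .\tag{2.5}$$

**Step 2: Telescoping.** Write $I(t_1,t_2)=\int_{t_1}^{t_2}\int_Z|u(t,f(z))|\,dz\,dt$, and let $\tau=t_2-t_1\le1$ and $\Lambda\ge2/\tau$. Apply (2.5) to the projection of $u(t_1+\tau/2)$ on $E_\Lambda$. From that time on, the remaining part of $u$ is bounded in $L^\infty$ by $C\tau^{-n/4}e^{-\Lambda\tau/4}\|u(t_1)\|$. Hence
$$\|u(t_2)\|\le Ce^{\Lambda^\beta}\Big(I(t_1,t_2)+\tau^{-n/4}e^{-\Lambda\tau/4}\|u(t_1)\|\Big).$$

Put $\sigma=\beta/(1-\beta)$ and $\Lambda=(K/\tau)^{1/(1-\beta)}$. Then $\Lambda^\beta=K^\sigma\tau^{-\sigma}$ and $\Lambda\tau=K\Lambda^\beta$. For a large constant $K$, with $F(\tau)=\exp(-2K^\sigma\tau^{-\sigma})$ and $q=2^{-1/\sigma}$, we obtain
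$$F(\tau)\|u(t_2)\|\le I(t_1,t_2)+F(q\tau)\|u(t_1)\| .$$
For $T\le1$, sum over the intervals $(q^{i+1}T/2,\,q^iT/2)$, $i\ge0$. This gives $F((1-q)T/2)\|u(T/2)\|\le I(0,T)$. The $L^2$–$L^\infty$ smoothing estimate yields $(O_\beta)$ for $T\le1$. The maximum principle extends it to $T>1$. ∎

## 3. Submanifolds of lower dimension

*Proof of Theorem 1.3.* After subdivision, $\omega\subset\bigcup_{i\le I}f_i([-1,1]^k)$. Each $f_i$ is holomorphic for $|z|\le2$, with values in a complex neighbourhood where (E) holds. For a unit vector $u_0\in E_\Lambda$, put
$$g_i(t,z)=(e^{-tA}u_0)(f_i(z)).$$
These functions are holomorphic, and bounded by $Ce^{C\sqrt\Lambda+2T\Lambda}$ for complex $|t|\le2T$, $|z|\le2$.

Requiring all $g_i$ to vanish to order $J$ at the origin imposes at most $IJ^{k+1}$ linear conditions. By (W), we can achieve this with $J\ge c\Lambda^{n/(2k+2)}$, where $c$ does not depend on $T$. The Schwarz lemma gives
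$$|g_i(t,z)|\le C2^{-J}e^{C\sqrt\Lambda+2T\Lambda},\qquad|t|\le T,\ |z|\le1 .$$
On the other hand, $\|u(T)\|\ge e^{-T\Lambda}$. Observability would force
$$J\log2\le3T\Lambda+C\sqrt\Lambda+O(1).$$
This fails for large $\Lambda$ if $n>2k+2$. It also fails if $n=2k+2$ and $3T<c\log2$.

On $\mathbb S^n$ with $n=2k+1$, let $\Lambda$ be an eigenvalue and take $u_0$ in its eigenspace. That space has dimension at least $c\Lambda^k$. Only the $IJ^k$ conditions in $z$ are needed, so again $J\ge c\Lambda$ is possible. We conclude in the same way. ∎

**Remark 3.1.** The same count without the time variable shows that the constant in a spectral inequality on $\omega$ is at least $\exp(c\Lambda^{n/(2k)})$ when $1\le k<n$. At $k=n/2$, therefore, no spectral inequality with a sublinear exponent exists. The time derivatives in (2.1) are essential there.

## 4. Observability from spheres

Fix $\beta\in(\frac34,1)$ and $m=\Lambda^\beta$. By Lemma 2.5, it suffices to prove (2.1) with $X'=\mathbb S^{n-1}$ and $f(\theta)=a+s\theta$. We work locally in $(a,s)$, and take $D\ge2s\sqrt\Lambda$. Call $u$ *small at $(a,s)$* if
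$$\|u\|\le1,\qquad|\mathsf A^ju(a+s\theta)|\le e^{-m}\quad(0\le j\le m,\ \theta\in\mathbb S^{n-1}).$$
The centre $a$ may have a small imaginary part.

### 4.1. Spherical harmonics of small functions

Give the sphere its normalized measure. For each $l$, fix a real orthonormal basis $\mathcal H_l$ of the homogeneous harmonic polynomials of degree $l$. Separation of variables gives, for $h\in\mathcal H_l$ and $u\in E_\Lambda$,
$$\int h(\theta)u(a+s\theta)\,d\theta=\frac{s^l}{n(n+2)\cdots(n+2l-2)}\,\big[h(\partial)\mathcal J_l(s^2A)u\big](a).\tag{4.1}$$
Here $\mathcal J_l(\mu)=\prod_\varsigma(1-\mu/\varsigma^2)$, where $\varsigma$ runs over the positive zeros of the Bessel function $J_{l+n/2-1}$. These zeros exceed $\max(l,1)$ and are more than $1$ apart [Wat]. Define
$$B_l(\lambda)=\prod_{\varsigma^2\le4s^2\Lambda}\Big(\lambda-\frac{\varsigma^2}{s^2\Lambda}\Big).$$
Then $\deg B_l\le D$, and $B_l=1$ for $l>D$.

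**Lemma 4.1.** *Let $u$ be small at $(a,s)$. If $h\in\mathcal H_l$, $|q|_1\le1$ and $l,\deg q\le m/\ell^2$, then*
$$\big|[h(\partial)(B_lq)(\mathsf A)u](a)\big|\le e^{-m/2}.$$

*Proof.* The function $G(\lambda)=B_l(\lambda)/\mathcal J_l(s^2\Lambda\lambda)$ is holomorphic for $|\lambda|<4$. It is bounded by $e^{CD}$ for $|\lambda|\le3$, because $\sum_{\varsigma^2>4s^2\Lambda}s^2\Lambda/\varsigma^2\le C\sqrt\Lambda$.

Truncate its Taylor series at degree $\lfloor m/2\rfloor$. Smallness and (E) give
$$|(Gq)(\mathsf A)u|\le e^{CD}(e^{-m}+3^{-m/2})$$
on the sphere. Apply (4.1) to this function. The constant in (4.1) is at least $e^{-Cm/\ell}$, and $\log3>1$. ∎

### 4.2. Moving the centre

*Proof of Theorem 1.4(1).* Fix $s$. By the Borel–Cantelli lemma, it suffices to exclude that (2.1) fails on a proportion at least $1/\Lambda$ of a small cube of centres. In that event, Lemma 2.2 gives a holomorphic $U(a)$, small at $(a,s)$, with $\|U(a)\|\ge\Lambda^{-C}$.

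Let $b$ be an even integer of size $C_1\Lambda^{n/(2n-2)}$, and let $K=e^{\ell^2}$. Since $n\ge3$, we have $D\le b\le m/\ell^4$.

**Step 1: Only low degrees remain.** For a polynomial $p(\zeta)$, let $T_p(a)$ be the value of $p(\partial_x)U(a)$ at $x=a$. Write $\zeta^2=\sum\zeta_i^2$. For $D\le j\le8b$ define
$$\Gamma_j(a,\theta)=\sum_{\substack{l\le D\\ l\equiv j\ (2)}}\ \sum_{h\in\mathcal H_l}T_{h\,(\zeta^2)^{(j-l)/2}}(a)\,h(\theta).$$
If $p$ is homogeneous of degree $j$, expand it in spherical harmonics. Lemma 4.1 controls all the degrees $l>D$, so
$$T_p(a)=\int p\,\Gamma_j(a,\cdot)\,d\theta+O\big(e^{-m/3}\|p\|_{L^2(\mathbb S^{n-1})}\big).\tag{4.2}$$

**Step 2: A relation.** Consider $\alpha\in\mathbb N^{n-1}$ with $|\alpha|\le b$ even. For large $C_1$ there are more than $N$ such indices. Apply Lemma 2.3 to the functions
$$K^{-|\alpha|}\Delta^{(b-|\alpha|)/2}\partial_a^\alpha U,$$
where only the first $n-1$ coordinates of $a$ are differentiated. Their norms are at most $\Lambda^{Cb}$ on half the polydisc. We obtain a relation with coefficients $c_\alpha(a)$. Put
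$$Q(a,y)=\sum_\alpha c_\alpha(a)(y/K)^\alpha .$$
The lemma gives $|Q(a,-y)|\ge\Lambda^{-C}$ for $a$ in a polydisc $\mathcal P$ of radius at least $\Lambda^{-C}$, and $y$ in a shrinking $\mathcal Y$ of $\{|y|\le K\}$.

By the chain rule, $[p(\partial_x)\partial_{a_i}U](a)=\partial_{a_i}T_p-T_{\zeta_ip}$. Apply $p(\partial_x)$ to the relation at $x=a$, with $p$ homogeneous of degree $J-b$ and $3b\le J\le8b$. Write $\theta=(\theta',\theta_n)$. After halving $\mathcal P$, (4.2) and Cauchy's estimates show that
$$F_J(a,\theta)=\sum_{|\gamma|\le b}\frac1{\gamma!}(\partial_y^\gamma Q)(a,-\theta')\,\partial_a^\gamma\Gamma_{J-|\gamma|}(a,\theta)$$
satisfies $|\int pF_J\,d\theta|\le e^{-m/4}\|p\|_{L^2(\mathbb S^{n-1})}$.

The polynomial $F_J$ has degree at most $2b\le J-b$ and the parity of $J-b$. On the sphere it thus coincides with a homogeneous polynomial of degree $J-b$. Hence $\|F_J\|_{L^2(\mathbb S^{n-1})}\le e^{-m/4}$.

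**Step 3: Extrapolation.** On the sphere, write
$$\Gamma_j=\Gamma_j^0(a,\theta')+\theta_n\Gamma_j^1(a,\theta'),$$
where $\Gamma_j^0,\Gamma_j^1$ are polynomials of degree at most $D$. Decompose $F_J$ in the same way. Its two components have coefficients at most $C^be^{-m/4}$. They are therefore bounded by $e^{-m/5}$ for complex $|y|\le K$.

For such $y$ we also have $|\partial_y^\gamma Q|/\gamma!\le(b/K)^{|\gamma|}$. Consequently, for $\iota=0,1$,
$$|Q(a,-y)|\,|\Gamma_J^\iota(a,y)|\le e^{-m/5}+\sum_{0<|\gamma|\le b}(b/K)^{|\gamma|}\,\big|\partial_a^\gamma\Gamma_{J-|\gamma|}^\iota(a,y)\big| .$$

Let $\mathcal P_J$ be concentric with $\mathcal P$, with radius multiplied by $1-J/(16b)$. Let $\eta_J$ be the supremum of $|\Gamma^0_J|$ and $|\Gamma^1_J|$ on $\mathcal P_J\times\mathcal Y$. Cauchy's estimates give
$$\eta_J\le\Lambda^Ce^{-m/5}+\sum_{\nu=1}^b(\Lambda^C/K)^\nu\eta_{J-\nu},\qquad3b\le J\le8b .$$
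For $2b\le J<3b$, (J) gives $\eta_J\le\Lambda^{Cb}K^D$. Since $K=e^{\ell^2}$, induction yields
$$\eta_J\le\Lambda^{Cb}K^{D-(J-3b)/2}.$$

In particular, $\eta_J\le\Lambda^{Cb}K^{-b}$ for $7b\le J\le8b$. Extrapolating a polynomial of degree $D$ from $\mathcal Y$ to $\{|y|\le K\}$ costs at most $\Lambda^{CD}$. So a bound of the same form holds for $\Gamma_J$ on the sphere.

Apply (4.2) with $p=(\zeta^2)^{7b/2}\zeta^\gamma$, $|\gamma|\le D$, and then (J). We find
$$\|A^{7b/2}U(a)\|\le\Lambda^{Cb}e^{-b\ell^2}.$$
But the left side is at least $\lambda_1^{7b/2}\Lambda^{-C}$, where $\lambda_1>0$ is the first eigenvalue. This is a contradiction. ∎

### 4.3. Moving the radius in the plane

*Proof of Theorem 1.4(2).* Fix $a$, and let $s$ range over a compact interval of admissible radii. Suppose that (2.1) fails on a set of radii of measure at least $2/\Lambda$. As before, it suffices to reach a contradiction.

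The polynomials $B_l$, $l\le D$, involve $O(\Lambda)$ Bessel zeros, and $N=O(\Lambda)$. Discard the radii for which one of the corresponding numbers $\varsigma^2/s^2$ lies within $\Lambda^{-4}$ of an eigenvalue at most $\Lambda$. They have measure $O(\Lambda^{-2})$. There remains a set $\mathcal B$ of measure at least $1/\Lambda$ such that, for $s\in\mathcal B$:

- some unit vector $u_s$ is small at $(a,s)$;
- all roots of the $B_l$ lie at distance at least $\Lambda^{-5}$ from the spectrum of $\mathsf A$.

Put $R=\lceil\Lambda^{3/4}\ell\rceil$, $b=\lfloor R/D\rfloor$ and $\psi_{h,j}(v)=[h(\partial)\mathsf A^jv](a)$. Expanding monomials in spherical harmonics, we deduce from (J) that
$$\|v\|\le e^{CD\ell}\max\{|\psi_{h,j}(v)|:\ h\in\mathcal H_l,\ l\le D,\ j\le D\}.\tag{4.3}$$

**Step 1: Construction of $b$ blocks.** We choose harmonics $h_1,\dots,h_b$ successively. Suppose that $h_1,\dots,h_{\nu-1}$ have been chosen, with degrees $l_i\le D$. For $s\in\mathcal B$ let $P=\prod_{i<\nu}B_{l_i}$. This polynomial has degree at most $R$, so $\|P(\mathsf A)u_s\|\ge\Lambda^{-5R}$. By (4.3),
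$$|\psi_{h,j}(P(\mathsf A)u_s)|\ge\Lambda^{-6R}$$
for some $h\in\mathcal H_l$ and some $l,j\le D$.

The roots $\rho$ of $B_l$ lie in $[0,4]$ and are $c/\Lambda$-separated. Their Lagrange polynomials satisfy $|L_\rho|_1\le\Lambda^{CD}$. Since $\lambda^j\equiv\sum_\rho\rho^jL_\rho$ modulo $B_l$, Lemma 4.1 gives a root $\rho$ for which $v_s=(L_\rho P)(\mathsf A)u_s$ satisfies $|\psi_{h,0}(v_s)|\ge\Lambda^{-7R}$.

Now $B_l$ divides $(\lambda-\rho)L_\rho$, and $B_{l_i}$ divides $P$. All quotients involved have norm at most $\Lambda^{CR}=e^{o(m)}$. Lemma 4.1 therefore gives, for $0\le j<R$,
$$\psi_{h,j}(v_s)=\rho^j\psi_{h,0}(v_s)+O(e^{-m/3}),\qquad\psi_{h_i,j}(v_s)=O(e^{-m/3})\quad(i<\nu).\tag{4.4}$$

The harmonic $h$ and the Bessel zero defining $\rho$ take $O(\Lambda)$ values. They are thus constant on a subset of $\mathcal B$ of outer measure at least $c\Lambda^{-2}$. Call this harmonic $h_\nu$. Choose $R$ radii in the subset that are $\Lambda^{-4}$-separated, and call the corresponding vectors $v_{\nu,1},\dots,v_{\nu,R}$. Their roots $\rho$ are $\Lambda^{-6}$-separated.

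**Step 2: A rank estimate.** The square matrix $\big(\psi_{h_i,j}(v_{\nu,p})\big)$ has size $bR$ and rank at most $N$. By (4.4), it lies within $e^{-m/4}$, in operator norm, of a block triangular matrix $\mathcal T$ with $\|\mathcal T\|\le\Lambda^{CR}$.

Each diagonal block of $\mathcal T$ is a Vandermonde matrix with rescaled columns. Its determinant has modulus at least $\Lambda^{-10R^2}$. Thus $|\det\mathcal T|\ge(\Lambda^{-10R})^{bR}$, and at least half of the singular values of $\mathcal T$ exceed $\Lambda^{-C'R}$. This is larger than $e^{-m/4}$. Hence
$$N\ge bR/2\ge c\Lambda\ell^2,$$
contradicting (W). ∎

## 5. Open questions

**Question 5.1.** For odd $n\ge3$ and a Euclidean domain, is almost every analytic submanifold of dimension $(n-1)/2$ an observation set in arbitrarily small time? The first case is a curve in $\mathbb R^3$. By Theorem 1.3, a positive answer must exclude eigenvalue multiplicities as large as those of the round sphere.

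**Question 5.2.** For $n\ge4$ and $k=n/2-1$, can observability hold at large times?

**Question 5.3.** Under (H1), is almost every translate of a given closed analytic hypersurface an observation set?

## Appendix A. Proof of Lemma 2.2

Rescale so that $\mathcal P=\{|w|<4\}$, and let $N_V=\dim V$. Fix an orthonormal basis of $V$, and adjoin to the family the coordinate forms multiplied by $e^{-m}$. Let $\phi(w)$ be $N_Vm$ plus the logarithm of the supremum of the moduli of all determinants of $N_V$ forms from the enlarged family. Then $\phi$ is continuous and plurisubharmonic, with $0\le\phi\le H:=2N_Vm$.

**Step 1: $\phi$ is stable near most real points.** Let $g$ be continuous and subharmonic on $\{|\zeta|<4\}\subset\mathbb C$, with $0\le g\le H$. For small $\eta$ and $|\zeta|\le\eta$, we claim that
$$\int_{-1}^1g(x+\zeta)\,dx\le\int_{-1}^1g(x)\,dx+CH\sqrt\eta .\tag{A.1}$$

Take a cutoff $0\le\chi\le1$, equal to $1$ on $[-1-\eta,1+\eta]$ and supported within $2\sqrt\eta$ of $[-1,1]$, with $\|\chi''\|_{L^1}\le C/\sqrt\eta$. The function $G(y)=\int\chi(x)g(x+iy)\,dx$ satisfies $0\le G\le CH$ and, in distributions, $G''\ge-CH/\sqrt\eta$. By convexity, $G(y)\le G(0)+CH|y|/\sqrt\eta$ for $|y|\le1$. This proves (A.1).

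Apply (A.1) to $\phi$ in one variable at a time. The average of $\phi(w+\zeta)-\phi(w)$ over $w\in[-1,1]^d$ is at most $CdH\sqrt\eta$ whenever $|\zeta|\le\eta$.

If $d\delta\le\eta/2$, the Poisson inequality bounds $\sup_{|w'-w|\le\delta}\phi(w')$ by the mean of $\phi$ on the torus of radius $\eta$ about $w$, plus $CdH\delta/\eta$. Taking $\eta=\delta^{2/3}$, we obtain
$$2^{-d}\int_{[-1,1]^d}\Big(\sup_{|w'-w|\le\delta}\phi(w')-\phi(w)\Big)dw\le CdH\delta^{1/3}.$$

Choose $\delta=\Lambda^{-C}$ with $C$ large. By Markov's inequality, there is a real point $w_0$ with two properties: some unit vector $v$ satisfies $|v|_{w_0}\le e^{-m}$, and $\phi\le\phi(w_0)+\frac12$ on $\{|w-w_0|\le\delta\}$.

**Step 2: Cramer's rule.** Choose forms $\psi_1,\dots,\psi_{N_V}$ whose determinant $\mathfrak d$ is maximal at $w_0$ up to a factor $e^{1/10}$. All determinants are bounded by $2|\mathfrak d(w_0)|$ for $|w-w_0|\le\delta$. By the Schwarz lemma, $|\mathfrak d(w)|\ge|\mathfrak d(w_0)|/2$ for $|w-w_0|\le\delta/6$.

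On this smaller polydisc, let $v_1(w),\dots,v_{N_V}(w)$ be the basis dual to the chosen forms. It is holomorphic in $w$. By Cramer's rule, every form of the enlarged family has modulus at most $4$ on each $v_j(w)$. Hence
$$|v_j(w)|_w\le4,\qquad e^{-m}\|v_j(w)\|\le4\sqrt{N_V}.$$

At $w_0$, all forms of the enlarged family have modulus at most $e^{-m}$ on $v$. The identity $v=\sum_j(\psi_j(w_0)v)\,v_j(w_0)$ then gives an index $j$ with $e^{-m}\|v_j(w_0)\|\ge1/N_V$. Set
$$U=\frac{e^{-m}v_j}{4\sqrt{N_V}} .$$
Then $\|U\|\le1$ and $|U(w)|_w\le e^{-m}$. The lower bound on $\|U(w_0)\|$ persists on a shrinking, by the Schwarz lemma. ∎

## References

- [AEWZ] J. Apraiz, L. Escauriaza, G. Wang, C. Zhang, *Observability inequalities and measurable sets*, J. Eur. Math. Soc. 16 (2014); arXiv:1202.4876.
- [BM] N. Burq, I. Moyano, *Propagation of smallness and control for heat equations*, J. Eur. Math. Soc. 25 (2023).
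- [BR] J. Bourgain, Z. Rudnick, *Restriction of toral eigenfunctions to hypersurfaces and nodal sets*, Geom. Funct. Anal. 22 (2012).
- [Bru] A. Brudnyi, *Bernstein type inequalities for restrictions of polynomials to complex submanifolds of $\mathbb C^N$*, arXiv:1612.08736.
- [Cor] J.-M. Coron, *Control and Nonlinearity*, Amer. Math. Soc., 2007.
- [CP] D. Coman, E. Poletsky, *Transcendence measures and algebraic growth of entire functions*, Invent. Math. 170 (2007).
- [CZ] C. Castro, E. Zuazua, *Unique continuation and control for the heat equation from an oscillating lower dimensional manifold*, SIAM J. Control Optim. 43 (2004/05).
- [Dol] S. Dolecki, *Observability for the one-dimensional heat equation*, Studia Math. 48 (1973).
- [GL] J. Galkowski, M. Léautaud, *Control from an interior hypersurface*, arXiv:1711.03939.
- [GLMO] A. W. Green, K. Le Balc'h, J. Martin, M.-A. Orsoni, *On the dimension of observable sets for the heat equation*, arXiv:2407.20954.
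- [Hör] L. Hörmander, *The spectral function of an elliptic operator*, Acta Math. 121 (1968).
- [HWW] S. Huang, G. Wang, M. Wang, *Observability inequality, log-type Hausdorff content and heat equations*, arXiv:2411.11573.
- [JL] D. Jerison, G. Lebeau, *Nodal sets of sums of eigenfunctions*, in Harmonic Analysis and Partial Differential Equations, Univ. Chicago Press, 1999.
- [LR] G. Lebeau, L. Robbiano, *Contrôle exact de l'équation de la chaleur*, Comm. Partial Differential Equations 20 (1995).
- [Mil] L. Miller, *A direct Lebeau–Robbiano strategy for the observability of heat-like semigroups*, Discrete Contin. Dyn. Syst. B 14 (2010).
- [NS] Yu. Netrusov, Yu. Safarov, *Weyl asymptotic formula for the Laplacian on domains with rough boundaries*, Comm. Math. Phys. 253 (2005).
- [Sam] E. H. Samb, *Internal null-controllability of the N-dimensional heat equation in cylindrical domains*, C. R. Math. 353 (2015).
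- [TZ] J. Toth, S. Zelditch, *Nodal intersections and geometric control*, arXiv:1708.05754.
- [Wat] G. N. Watson, *A Treatise on the Theory of Bessel Functions*, Cambridge Univ. Press, 1944.
- [Xie] S. Xie, *Observability inequalities for heat equations with critical log-type Hausdorff content*, arXiv:2612.09649.
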